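# Griffiths' second inequality fails for non-abelian ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Griffiths' second inequality holds for ferromagnets with one- or two-component spins. Its extension to $N\ge3$ components has been open since Ginibre's work of 1970. We show that it is false for every $N\notin\{1,2,4,8\}$, in particular for classical Heisenberg spins. It fails already for two-point functions and for two-body interactions $J\,\sigma_i\cdot\sigma_j+K(\sigma_i\cdot\sigma_j)^2$ with $J,K\ge0$. In such a ferromagnet, cooling can decrease a two-point function. The obstruction is Hurwitz's theorem on the composition of quadratic forms. We also disprove Abdesselam's coefficientwise conjecture for the $O(N)$ model for every $N\ge3$. The subclass of purely bilinear interactions remains open.

## 1. Introduction

### The problem

Let $V$ be a finite set. Give each $i\in V$ a spin $\sigma_i\in S^{N-1}\subset\mathbb R^N$, and let $d\sigma$ be the product of the uniform probability measures. Put $Q_{ij}=\sigma_i\cdot\sigma_j$. A *monomial* is a finite product of the $Q_{ij}$. An *$O(N)$ ferromagnet* is a probability measure
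$$\langle f\rangle_W=Z^{-1}\int f\,e^{W}d\sigma ,$$
where $W$ is a linear combination of monomials with nonnegative coefficients, up to an additive constant.

Griffiths' second inequality, also called GKS 2, asserts that
$$\langle fg\rangle_W\ge\langle f\rangle_W\langle g\rangle_W\quad\text{for all ferromagnets }W\text{ and all monomials }f,g. \tag{G}$$
Equivalently, correlations are nondecreasing in every coupling. This is the formulation in Abdesselam [1, §1], where the case $N\ge3$ is stated as an open problem.

Conjecture 1.1 of [1] asserts more for the $O(N)$ model with $N\ge3$: every Taylor coefficient of $Z^2\operatorname{Cov}_W(f,g)$ in the couplings is nonnegative. Let a prime denote evaluation at an independent copy $\sigma'$. The conjecture says that
$$\iint (f-f')(g-g')\prod_{k}(h_k+h_k')\,d\sigma\,d\sigma'\ge0 \tag{CG}$$
for all monomials $f,g,h_1,h_2,\dots$, with repetitions allowed.

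### Previous results

- Griffiths [7] and Kelly and Sherman [10] proved (G) for $N=1$. Ginibre [6] proved (G) and (CG) for $N=1,2$.
- Dunlop [3] and Kunz, Pfister and Vuillermot [11] proved inequalities for individual spin components when $N=3,4$. These remain the tools used in current work; see [5, Appendix A].
- Sylvester [14] showed that the auxiliary inequality behind Ginibre's proof fails for all $N\ge3$. He stressed that this need not mean that Griffiths' inequalities fail.
- Herbst [8] proved (G) for all $N$ when $W=0$.
- Abdesselam [1] proved analogues of (CG) for all $N$ in the limit of large powers of the observables.

To my knowledge, neither (G) nor (CG) had been decided for any $N\ge3$.

### New results

**Theorem 1.** *Let $N\notin\{1,2,4,8\}$. There are a finite set $V\supset\{0,1,2\}$ and couplings $J_{ij},K_{ij}\ge0$ such that the ferromagnet*
$$W=\sum_{\{i,j\}}\big(J_{ij}Q_{ij}+K_{ij}Q_{ij}^2\big) \tag{1}$$
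*satisfies $\langle Q_{01}Q_{02}\rangle_W<\langle Q_{01}\rangle_W\langle Q_{02}\rangle_W$. In particular, (G) is false.*

Interaction (1) is the bilinear–biquadratic, or mixed isovector/isotensor, model [12].

**Corollary 2.** *For the same $N$, there are a ferromagnet $W$ of the form (1) and numbers $0<\beta_1<\beta_2$ such that*
$$\langle Q_{01}\rangle_{\beta_2W}<\langle Q_{01}\rangle_{\beta_1W}.$$
*Here and in Theorem 1, $V$ can be taken to be a box in $\mathbb Z^3$ with inhomogeneous nearest-neighbour couplings.*

**Theorem 3.** *Inequality (CG) is false for every $N\ge3$, already for $|V|=7$.*

The dimensions $1,2,4,8$ are explained by a zero-temperature consequence of (G), which we determine exactly. For a finite graph with edge weights $J_e\ge0$ and edge signs $s_e\in\{\pm1\}$, define the frustration energy
$$\mathcal E_N(s)=\min_\sigma\sum_eJ_e(1-s_eQ_e).$$

**Theorem 4.** *The inequality $\mathcal E_N(st)\le\mathcal E_N(s)+\mathcal E_N(t)$ holds for all weighted graphs and all signings $s,t$ if and only if $N\in\{1,2,4,8\}$.*

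**What is not proved.** We do not decide (G) for $N=4,8$. We also do not decide it within the subclass $K_{ij}\equiv0$ of (1), which is the version posed in [8]. The $\mathbb{CP}^{N-1}$ half of the conjecture in [1] is not addressed. Theorem 1 does show that a proof for the bilinear Heisenberg model cannot apply to all ferromagnetic interactions, as the proofs for $N=1,2$ do.

### Method

Our argument resembles the key step in Sra's proof of a Koteljanskii inequality for permanents [13]. There, the moduli of a complex Gaussian vector act as the couplings of a plane rotator. After the angles are integrated out, Ginibre's inequality yields total positivity (MTP$_2$) of the law of the moduli.

We use a similar passage in the contrapositive, with two signs in place of the moduli. Inequality (G) would make the law of the signs MTP$_2$. At low temperature, MTP$_2$ becomes subadditivity of ground state energies. For suitable couplings, subadditivity forces the existence of a norm-preserving multiplication on $\mathbb R^N$, and the following theorem applies.

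**Hurwitz's theorem [9].** *A bilinear map $\Phi:\mathbb R^N\times\mathbb R^N\to\mathbb R^N$ with $|\Phi(x,y)|=|x||y|$ for all $x,y$ exists if and only if $N\in\{1,2,4,8\}$.*

The link between such maps and eigenfunctions on products of spheres is classical in the theory of harmonic maps [4]. The compactness argument in Section 4 is of the type used in [2].

## 2. From Griffiths' inequality to ground state energies

Let $L$ be a graph on $V$ containing the edges $\{0,1\}$ and $\{0,2\}$. Define the set of *locked* configurations
$$\Omega=\{\sigma:\ \sigma_i=\pm\sigma_j\text{ for all }\{i,j\}\in L\}.$$
On $\Omega$, the observables $Q_{01}$ and $Q_{02}$ take only the values $\pm1$. For signs $a,b$, let
$$\Omega_{ab}=\{\sigma\in\Omega:\ Q_{01}=a,\ Q_{02}=b\}.$$
These four sets are nonempty, compact and relatively open in $\Omega$.

**Proposition 5.** *Let $H=\sum_k c_k(1-f_k)$, where $c_k\ge0$ and the $f_k$ are monomials. Put $E_{ab}=\min_{\Omega_{ab}}H$, and suppose that*
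$$E_{--}>E_{-+}+E_{+-}. \tag{2}$$
*Then there are finite $\beta,K>0$ such that the ferromagnet*
$$W=-\beta H+K\sum_{e\in L}Q_e^2$$
*has $\operatorname{Cov}_W(Q_{01},Q_{02})<0$.*

*Proof.* Let $\nu_K$ be the probability measure proportional to $\exp(K\sum_{e\in L}Q_e^2)\,d\sigma$. The set of maximizers of $\sum_{e\in L}Q_e^2$ is $\Omega$. So every weak limit point of $\nu_K$ as $K\to\infty$ is supported on $\Omega$.

Each $\nu_K$ is invariant under flipping any one spin, and under rotating all spins in one connected component of $L$. These operations generate a compact group that acts transitively on $\Omega$. Hence $\nu_K$ converges to the unique invariant probability measure $\nu$ on $\Omega$, and $\nu$ has full support.

Now integrate out everything except the two signs:
$$Z_{ab}(\beta)=\int_{\Omega_{ab}}e^{-\beta H}d\nu .$$
Weak convergence gives
$$\lim_{K\to\infty}\operatorname{Cov}_W(Q_{01},Q_{02})
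=\frac{4\,(Z_{++}Z_{--}-Z_{-+}Z_{+-})}{(Z_{++}+Z_{+-}+Z_{-+}+Z_{--})^2}. \tag{3}$$
Thus (G) would force $(a,b)\mapsto Z_{ab}$ to be MTP$_2$.

Since $\nu$ has full support and $\Omega_{ab}$ is open and compact, $-\beta^{-1}\log Z_{ab}(\beta)\to E_{ab}$ as $\beta\to\infty$. Also $E_{++}=0$, because $H\ge0$ and $H$ vanishes when all spins are equal. By (2), the right side of (3) is negative for large $\beta$. Fix such a $\beta$, and then take $K$ large. ∎

## 3. Proof of Theorem 4

**Sufficiency.** Let $N\in\{1,2,4,8\}$ and let $\Phi$ be as in Hurwitz's theorem. Let $\sigma$ and $\tau$ be minimizers for $s$ and $t$. Choose $R\in O(N)$ according to Haar measure, and put $\rho_i=\Phi(R\sigma_i,\tau_i)$. These are unit vectors.

Let $\mathbf e_1,\dots,\mathbf e_N$ be the standard basis. We have $\mathbb E[(R\sigma_i)(R\sigma_j)^{\mathsf T}]=(\sigma_i\cdot\sigma_j)I/N$, and each $\Phi(\mathbf e_k,\cdot)$ is a linear isometry. Therefore
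$$\mathbb E[\rho_i\cdot\rho_j]=\frac{\sigma_i\cdot\sigma_j}{N}\sum_k\Phi(\mathbf e_k,\tau_i)\cdot\Phi(\mathbf e_k,\tau_j)=(\sigma_i\cdot\sigma_j)(\tau_i\cdot\tau_j).$$
For $x,y\le1$ we have $1-xy\le(1-x)+(1-y)$. Apply this on each edge, with $x=s_eQ_e(\sigma)$ and $y=t_eQ_e(\tau)$. The mean energy of $\rho$ for the signing $st$ is then at most $\mathcal E_N(s)+\mathcal E_N(t)$, and so is the minimum.

**Necessity.** Put $n=N^2$. Let $v_1,\dots,v_n$ be the unit vectors $\mathbf e_i$ and $(\mathbf e_i\pm\mathbf e_j)/\sqrt2$ for $i<j$. They have two properties:

- $\sum_pv_pv_p^{\mathsf T}=NI$;
- a quadratic form that vanishes at every $v_p$ is zero.

By the first property, the Gram matrix $\Gamma_{pq}=v_p\cdot v_q$ is $N$ times the orthogonal projection of $\mathbb R^n$ onto
$$U=\{(v_p\cdot w)_p:\ w\in\mathbb R^N\}.$$
For any unit vectors $u_1,\dots,u_n\in\mathbb R^N$ we thus have $\sum_{p,q}\Gamma_{pq}\,u_p\cdot u_q\le Nn$. Equivalently,
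$$\sum_{p<q}\big(|\Gamma_{pq}|-\Gamma_{pq}\,u_p\cdot u_q\big)\ \ge\ \kappa:=\sum_{p<q}|\Gamma_{pq}|-\frac{(N-1)n}2. \tag{4}$$
Equality holds exactly when each of the $N$ coordinates of $(u_p)_p$ lies in $U$. This is the case for $u_p=v_p$.

Take the vertex set $\{1,\dots,n\}^2$. For each $r$, and each $p<q$ with $\Gamma_{pq}\ne0$, add a horizontal edge $\{(p,r),(q,r)\}$ and a vertical edge $\{(r,p),(r,q)\}$. Give both the weight $|\Gamma_{pq}|$. Let $s$ equal $\operatorname{sign}\Gamma_{pq}$ on horizontal edges and $+1$ on vertical edges. Define $t$ in the same way with the two directions exchanged.

Apply (4) to each row, and test with $\sigma_{(p,q)}=v_p$. This gives $\mathcal E_N(s)=n\kappa$. Likewise $\mathcal E_N(t)=n\kappa$. Applying (4) to all rows and all columns gives $\mathcal E_N(st)\ge2n\kappa$.

Suppose that subadditivity holds. Then a minimizer $\sigma$ for $st$ attains equality in (4) on every row and every column. Each of its coordinates therefore lies in
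$$(U\otimes\mathbb R^n)\cap(\mathbb R^n\otimes U)=U\otimes U .$$
This means that $\sigma_{(p,q)}=\Phi(v_p,v_q)$ for a bilinear map $\Phi:\mathbb R^N\times\mathbb R^N\to\mathbb R^N$.

The function $|\Phi(x,y)|^2-|x|^2|y|^2$ is a quadratic form in each variable, and it vanishes at all pairs $(v_p,v_q)$. By the second property, applied in each variable in turn, it vanishes identically. Hurwitz's theorem gives $N\in\{1,2,4,8\}$. ∎

**An explicit counterexample to (G).** Let $N\notin\{1,2,4,8\}$. Add three sites $0,1,2$ to the graph above, let $L=\{\{0,1\},\{0,2\}\}$, and put
$$H=\sum_eJ_e\Big(1-Q_{01}^{(1-s_e)/2}\,Q_{02}^{(1-t_e)/2}\,Q_e\Big).$$
Then $E_{-+}=\mathcal E_N(s)$, $E_{+-}=\mathcal E_N(t)$ and $E_{--}=\mathcal E_N(st)$, so (2) holds. By Proposition 5, (G) fails on $N^4+3$ sites. This example uses four-spin couplings. The next section removes them.

## 4. Two-body interactions: proof of Theorem 1

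Fix $N\notin\{1,2,4,8\}$ and put $d=N-1$. We construct an energy $H$ with only bilinear terms that satisfies (2). The sites will be the cells of a fine partition of
$$X=S^{N-1}\times S^{N-1},$$
and antipodal cells will be locked to each other. Each locked pair can choose its own sign. The point is that bounded energy forces these signs to agree across $X$ in the continuum limit.

### Notation

Give $X$ the product metric and the uniform probability measure. Define the isometries
$$\alpha_0=\mathrm{id},\qquad\alpha_1(x,y)=(-x,y),\qquad\alpha_2(x,y)=(x,-y).$$
The space $L^2(X)$ has an orthonormal basis $(\varphi_m)$ of products of spherical harmonics. If $\varphi_m$ has degrees $(k,l)$, then its eigenvalue for $-\Delta$ is
$$\mu_m=k(k+N-2)+l(l+N-2).$$

Let $p_\varepsilon\ge0$ be the heat kernel of $X$. For $u\in L^2(X;\mathbb R^N)$ with coefficients $\hat u(m)\in\mathbb R^N$, define
$$D(u)=\sum_m\mu_m|\hat u(m)|^2\in[0,\infty],$$
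$$D_\varepsilon(u)=\sum_m\frac{1-e^{-\varepsilon\mu_m}}{\varepsilon}|\hat u(m)|^2=\frac1{2\varepsilon}\iint p_\varepsilon(z,z')\,|u(z)-u(z')|^2\,dz\,dz' .$$
Thus $D(u)<\infty$ exactly when $u$ is in the Sobolev space $H^1$. The form $D_\varepsilon$ is a nonnegative quadratic form, and
$$D_\varepsilon(u)\le\min\{D(u),\ \varepsilon^{-1}\|u\|_2^2\}. \tag{5}$$
The maps $(x,y)\mapsto x$ and $(x,y)\mapsto y$ both have $D=d$.

### Step 1: an energy gap

**Lemma 6.** *There is $\delta\in(0,1]$ such that every measurable $u:X\to S^{N-1}$ with $u\circ\alpha_1=u\circ\alpha_2=-u$ almost everywhere satisfies $D(u)\ge2d+\delta$.*

*Proof.* Only harmonics with both $k$ and $l$ odd occur in $u$. The component with $k=l=1$ is the restriction to $X$ of a bilinear map $\Phi$, and its eigenvalue is $2d$. All other eigenvalues that occur are at least $2d+1$. Since $|u|=1$,
$$D(u)\ge2d+\|u-\Phi\|_2^2\ge2d+\int_X(1-|\Phi|)^2 .$$
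The last integral is a continuous function on the finite-dimensional space of bilinear maps, and it tends to infinity as $\Phi\to\infty$. So it attains its minimum. By Hurwitz's theorem the minimum is positive. ∎

### Step 2: three marked spins

Fix a unit vector $w$, and fix $r>0$ with $3Nr^2\le\delta/8$. Let
$$B=\{(x,y)\in X:\ |x-w|<r,\ |y-w|<r\},$$
and write $|B|$ for its measure. For measurable $u:X\to S^{N-1}$ and unit vectors $\sigma_0,\sigma_1,\sigma_2$, put
$$P(u;\sigma_0,\sigma_1,\sigma_2)=\frac N{|B|}\sum_{k=0}^2\int_B|u\circ\alpha_k-\sigma_k|^2 .$$
Call $u$ *locked* if $|u\cdot(u\circ\alpha_k)|=1$ almost everywhere for $k=1,2$.

**Lemma 7.** *There is $\varepsilon>0$ such that every locked $u:X\to S^{N-1}$ and every unit vector $v$ satisfy*
$$D_\varepsilon(u)+P(u;v,-v,-v)\ge M:=2d+\tfrac34\delta .$$

*Proof.* Suppose not. Then there are $\varepsilon_j\to0$, locked maps $u_j$ and unit vectors $v_j$ for which the left side is less than $M$.

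Fix $T>0$. If $\varepsilon_j\le1/T$ and $\mu\ge T$, then $(1-e^{-\varepsilon_j\mu})/\varepsilon_j\ge T/2$. Hence, for all large $j$,
$$\sum_{\mu_m\ge T}|\hat u_j(m)|^2\le 2M/T .$$
Pass to a subsequence along which $v_j\to v$ and every coefficient $\hat u_j(m)$ converges. The tail bound shows that $u_j$ converges in $L^2$ to some $u$. A further subsequence converges almost everywhere, so $u$ is sphere-valued and locked. By Fatou's lemma for the series, and by continuity of $P$,
$$D(u)+P(u;v,-v,-v)\le M. \tag{6}$$

In particular $u\in H^1\cap L^\infty$. For $k=1,2$, the function $\chi_k=u\cdot(u\circ\alpha_k)$ therefore lies in $H^1\cap L^\infty$. From $\chi_k^2=1$ we get $\chi_k\nabla\chi_k=0$, and so $\nabla\chi_k=0$. Since $X$ is connected, $\chi_k$ is constant almost everywhere.

If $\chi_k=+1$ for some $k\in\{1,2\}$, then
$$|u-v|^2+|u\circ\alpha_k+v|^2=|u-v|^2+|u+v|^2=4.$$
This gives $P\ge4N>M$, contradicting (6). Hence $\chi_1=\chi_2=-1$. Lemma 6 now gives $D(u)\ge2d+\delta>M$, which again contradicts (6). ∎

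Fix this $\varepsilon$ from now on.

### Step 3: the finite system

Let $0<\eta<1$. Partition an open hemisphere of $S^{N-1}$ into finitely many sets of positive measure and diameter at most $\eta$. Choose a point in each set, and reflect the sets and the points through the origin. Up to a null set, this partitions the sphere. It also defines a map $q$ into $S^{N-1}$ that is constant on each set and satisfies
$$q(-x)=-q(x),\qquad|q(x)-x|\le\eta .$$

Let $\mathcal C$ be the product partition of $X$. The maps $\alpha_1$ and $\alpha_2$ permute its cells and fix none of them. Put $V=\mathcal C\sqcup\{0,1,2\}$. A spin configuration on $V$ is the same as a map $u:X\to S^{N-1}$ that is constant on cells, together with three spins $\sigma_0,\sigma_1,\sigma_2$. Define
$$H=D_\varepsilon(u)+P(u;\sigma_0,\sigma_1,\sigma_2).$$
Since $|\sigma_i-\sigma_j|^2=2(1-Q_{ij})$, we have $H=\sum_{\{i,j\}}c_{ij}(1-Q_{ij})$, where
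$$c_{CC'}=\frac2\varepsilon\int_C\!\int_{C'}p_\varepsilon\ge0,\qquad
c_{kC}=\frac{2N\,|B\cap\alpha_kC|}{|B|}\ge0\quad(k=0,1,2),$$
and $c_{01}=c_{02}=c_{12}=0$.

Let $L$ consist of $\{0,1\}$, $\{0,2\}$ and all pairs $\{C,\alpha_kC\}$ with $C\in\mathcal C$ and $k=1,2$. Configurations in $\Omega$ give locked maps $u$. By Lemma 7, for every $\eta$,
$$E_{--}\ge2d+\tfrac34\delta. \tag{7}$$

The configuration $u(x,y)=q(x)$ with $(\sigma_0,\sigma_1,\sigma_2)=(w,-w,w)$ lies in $\Omega_{-+}$. Write $q(x)=x+(q(x)-x)$. The triangle inequality for $\sqrt{D_\varepsilon}$ and (5) give
$$E_{-+}\le\big(\sqrt d+\eta/\sqrt\varepsilon\big)^2+3N(r+\eta)^2 .$$
The configuration $u(x,y)=q(y)$ with $(\sigma_0,\sigma_1,\sigma_2)=(w,w,-w)$ gives the same bound for $E_{+-}$.

As $\eta\to0$, this bound tends to $d+3Nr^2\le d+\delta/8$. Choose $\eta$ so that it is at most $d+\delta/4$. Together with (7), this gives
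$$E_{-+}+E_{+-}\le2d+\tfrac12\delta<E_{--}.$$
Proposition 5 now yields Theorem 1, with $J_{ij}=\beta c_{ij}$, with $K_{ij}=K$ on the edges of $L$, and with $K_{ij}=0$ elsewhere. ∎

## 5. Proof of Corollary 2

**Temperature.** Let $W$ be as in Theorem 1, and put
$$F(\beta,\lambda)=\langle Q_{01}\rangle_{\beta W+\lambda Q_{02}}.$$
This function is smooth, and $\partial_\lambda F(1,0)<0$. Choose $\lambda>0$ with $\partial_\lambda F(1,\lambda)<0$. Then choose an integer $\ell\ge2$ with
$$\partial_\beta F(1,\lambda)+\ell\lambda\,\partial_\lambda F(1,\lambda)<0 .$$
The left side is the derivative of $\beta\mapsto F(\beta,\lambda\beta^\ell)$ at $\beta_1=1$. So there is $\beta_2>1$ with
$$F(\beta_2,\lambda\beta_2^\ell)<F(1,\lambda). \tag{8}$$

Join the sites $0$ and $2$ by $m$ new, internally disjoint paths of $\ell$ edges each. Give every new edge the bilinear coupling $c>0$ determined by $mc^\ell N^{1-\ell}=\lambda$. Call the resulting ferromagnet $W_m$.

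Fix $\beta$. After normalization, the kernel $e^{\beta c\,x\cdot y}$ equals $1+k(x,y)$, where $k$ has mean zero in each variable and $k=\beta c\,x\cdot y+O(c^2)$ uniformly. Its $\ell$-fold convolution is therefore $1+k^{*\ell}$. Since $\int(x\cdot z)(z\cdot y)\,dz=x\cdot y/N$, integrating out one path gives a constant multiple of
$$1+(\beta c)^\ell N^{1-\ell}Q_{02}+O(c^{\ell+1}).$$
As $m\to\infty$, the $m$-th power of this expression converges uniformly to $\exp(\lambda\beta^\ell Q_{02})$. Hence $\langle Q_{01}\rangle_{\beta W_m}\to F(\beta,\lambda\beta^\ell)$. By (8), the ferromagnet $W_m$ has the required property for large $m$.

**Nearest-neighbour couplings.** Relabel the sites of either example as $1,\dots,n$. Partition the box $\{1,\dots,n\}^2\times\{0,1\}$ into the connected sets
$$T_i=\{(i,y,0):1\le y\le n\}\cup\{(x,i,1):1\le x\le n\}.$$
For $i<j$, place the couplings $J_{ij},K_{ij}$ on the edge from $(i,j,0)\in T_i$ to $(i,j,1)\in T_j$. Place a bilinear coupling $A$ on every edge inside a set $T_i$, and set all other couplings to zero.

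Let $A\to\infty$ at a fixed positive inverse temperature. The invariance argument in Proposition 5 shows that the spins in each $T_i$ become equal, and that their common values have the original Gibbs law. The strict inequalities therefore persist for large finite $A$. ∎

## 6. Proof of Theorem 3

We first compute a Ginibre integral with ten minus signs. That Ginibre integrals can be negative for $N\ge3$ is Sylvester's discovery [14], and we include a calculation for completeness. Such an integral is not itself of the form (CG), which has only two minus signs. The new step is to convert it into one.

**Lemma 8.** *With the product taken over the ten edges of the complete graph $K_5$,*
$$I_N:=\iint\prod_{e\in K_5}(Q_e-Q_e')\,d\sigma\,d\sigma'=-\frac{96\,(N+1)(N-1)(N-2)}{N^8(N+2)^4}.$$

*Proof.* For an edge set $A$, let $z(A)=\int\prod_{e\in A}Q_e\,d\sigma$. Expanding the product gives
$$I_N=\sum_A(-1)^{|A|}z(A)z(A^c).$$
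Only the 64 sets $A$ with all degrees even contribute. Put $\gamma=1/(N(N+2))$. We use the standard moments
$$\int(x\cdot a)(x\cdot b)\,dx=\frac{a\cdot b}N,$$
$$\int\prod_{i=1}^4(x\cdot a_i)\,dx=\gamma\big[(a_1\cdot a_2)(a_3\cdot a_4)+(a_1\cdot a_3)(a_2\cdot a_4)+(a_1\cdot a_4)(a_2\cdot a_3)\big].$$

A cycle of length $k$ has $z=N^{1-k}$. The complement of a triangle is an edge whose ends are also joined by three paths of length two, so it has $z=3\gamma/N^3$. The complement of a 4-cycle is two triangles sharing a vertex, so it has $z=N^{-4}$. The complement of a 5-cycle is a 5-cycle.

For $K_5$ itself, integrate out $\sigma_5$, then $\sigma_1$, then $\sigma_2$:
$$\begin{aligned}
z(K_5)&=3\gamma\int Q_{12}^2Q_{34}^2Q_{13}Q_{14}Q_{23}Q_{24}\\
&=3\gamma^2\int Q_{34}^2Q_{23}Q_{24}\,(Q_{34}+2Q_{23}Q_{24})\\
&=3\gamma^2\int Q_{34}^2\Big(\frac{Q_{34}^2}N+2\gamma(1+2Q_{34}^2)\Big)=3\gamma^4(5N+22).
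\end{aligned}$$

There are 10 triangles, 15 four-cycles and 12 five-cycles. Counting complements as well, we obtain
$$I_N=\frac{6(5N+22)}{N^4(N+2)^4}-\frac{60}{N^6(N+2)}+\frac{30}{N^7}-\frac{12}{N^8}.$$
The lemma follows from the identity
$$N^4(5N+22)-10N^2(N+2)^3+(5N-2)(N+2)^4=-16(N+1)(N-1)(N-2).\qquad∎$$

*Proof of Theorem 3.* Let $N\ge3$. Add two sites $6,7$ to $K_5$ and put $S=Q_{67}$. In (CG), take $f=g=S$. For the $h_k$, take the ten monomials $SQ_e$ with $e\in K_5$, together with $m$ copies of $S^2$. The left side of (CG) is then
$$\mathbb E\big[(S^2+S'^2)^m\,\Psi(S,S')\big],\qquad
\Psi(a,b)=(a-b)^2\iint\prod_{e\in K_5}(aQ_e+bQ_e')\,d\sigma\,d\sigma' .$$

The variables $S$ and $S'$ are independent and symmetric, each with support $[-1,1]$. As $m\to\infty$, their joint law tilted by $(S^2+S'^2)^m$ converges to the uniform law on the four points $(\pm1,\pm1)$. We have
$$\Psi(1,1)=\Psi(-1,-1)=0,\qquad\Psi(1,-1)=\Psi(-1,1)=4I_N .$$
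Therefore
$$\lim_{m\to\infty}\frac{\mathbb E[(S^2+S'^2)^m\Psi(S,S')]}{\mathbb E[(S^2+S'^2)^m]}=2I_N<0,$$
and (CG) fails for all large $m$. ∎
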